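\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Rn{{{\mathbb R}^n}}
\def\Tn{{{\mathbb T}^n}}
\def\Zn{{{\mathbb Z}^n}}
\def\Scal{{\mathcal S}}
\def\Mcal{{\mathcal M}}
\def\Ucal{{\mathcal U}}
\def\eps{\varepsilon}
\def\va{\varphi}
\def\supp{\operatorname{supp}}
\def\n#1{{\left\|{#1}\right\|}}

\begin{document}

\title[Pseudo-differential operators and non-squeezing]
{Pseudo-differential operators on the torus and
symplectic non-squeezing}
\author{Claude}
\date{Autonomous unpublished manuscript}

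\begin{abstract}
The bottom of the spectrum of a pseudo-differential operator with a
non-negative symbol, on the torus or on $\Rn$, is shown to be a
symplectic invariant of the symbol, up to constant factors and an
error $O(h^{2-\eps})$. It is comparable with the lowest level at
which a sublevel set of the symbol contains a symplectic ball of
radius $\sqrt h$. In contrast with the theory of Fefferman and Phong,
the embedding of the ball is completely arbitrary. The error cannot
be reduced to $O(h^2)$. As an application, subelliptic estimates for
non-negative toroidal symbols of order two are characterized by a
non-squeezing property.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we show that the best lower bound for a
pseudo-differential operator with a non-negative symbol is determined
by the symplectic topology of the sublevel sets of the symbol. Let
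$a\geq0$ be a smooth function on $\Tn\times\Rn$ or on $\Rn\times\Rn$,
bounded together with all its derivatives. Let $\lambda_h(a)$ be the
infimum of the spectrum of its Weyl quantization $a^w(x,hD)$, and put
\begin{equation}\label{EQ:mu}
 \mu_h(a)=\inf_\Phi\ \max_{|X|\leq\sqrt h}\ a(\Phi(X)),
\end{equation}
where $\Phi$ runs over {\em all} symplectic embeddings of the closed
ball of radius $\sqrt h$ into the phase space. Thus $\mu_h(a)$ is the
level $E$ at which the Gromov width of $\{a<E\}$ passes $\pi h$. Our
main result, Theorem \ref{THM:main}, states that for every $\eps>0$
\begin{equation}\label{EQ:intro}
 C^{-1}\mu_h(a)-Ch^{2-\eps}\ \leq\ \lambda_h(a)\ \leq\
 C\mu_h(a)+Ch^{2-\eps}.
\end{equation}
Nothing is assumed about the zero set of $a$. For a bounded symbol
which is comparable to $\min(x_1^2+\xi_1^2,1)$ we have
$\lambda_h(a)\approx h$ by Heisenberg's inequality, and
$\mu_h(a)\gtrsim h$ is Gromov's non-squeezing theorem \cite{Gr85}, up
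to a constant. Estimate \eqref{EQ:intro} says that these two
uncertainty principles give the same answer for every non-negative
symbol.

Ruzhansky and Turunen \cite{RT10} developed the quantization of
symbols on $\Tn\times\Zn$, and named lower bounds of Fefferman--Phong
type and global hypoellipticity among the problems which it should
serve. The inequality of Fefferman and Phong \cite{FP78} gives
$\lambda_h(a)\geq-Ch^2$. The true size of $\lambda_h(a)$ was the
subject of their papers \cite{FP80,FP81,FP82}, see also \cite{Fe83}
and \cite{Le87}. They compared the operator with the values of its
symbol on canonical images of a cube, where the canonical
transformations obey bounds on their derivatives. The left
inequality in \eqref{EQ:intro} is essentially theirs \cite{FP82}. We
include a proof, since it comes from the decomposition which we need
anyway. The programme was continued by Lerner and Nourrigat
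\cite{LN90} and by H\'erau \cite{He00}, among others.

The new part of \eqref{EQ:intro} is the right inequality. It says that
an arbitrarily distorted symplectic ball in $\{a\leq E\}$ forces the
existence of a state of energy $O(E+h^{2-\eps})$. Such a ball cannot
be quantized by a Fourier integral operator with any control of the
errors. Moreover, sets which look thin may contain large symplectic
balls: Guth \cite{Gu08} embedded an arbitrarily large
four-dimensional ball into the product of a disc with a punctured
torus of area one. The link between symplectic capacities and the
uncertainty principle is well understood for quadratic symbols, see de
Gosson and Luef \cite{GL09}. A different link, between displacement
energy and the speed of quantum evolution, was found by Charles and
Polterovich \cite{CP18}. We do not know of an earlier result which
bounds the spectrum of a general operator by means of an unrestricted
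symplectic embedding.

We give two consequences. First, the bottom of the spectrum is
preserved, up to constants and the error in \eqref{EQ:intro}, by every
symplectic homeomorphism which carries one symbol into another. This
is a substitute for Egorov's theorem which needs no regularity.
Secondly, a toroidal symbol $\sigma\geq0$ of order two defines an
operator which is subelliptic of order $s$ if and only if, for some
$c>0$, the set $\{\widetilde\sigma<c|\xi|^{2s}\}$ contains no
symplectic unit ball near infinity. Here $\widetilde\sigma$ is an
extension of $\sigma$ from the lattice. We note that our results
concern lower bounds only. Whether the higher eigenvalues are
described by packings with arbitrary symplectic balls is left open.

The proof has three ingredients. The first is a decomposition of the
phase space at a fixed energy. It follows the idea of Fefferman and
Phong of alternating Calder\'on--Zygmund decompositions with canonical
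transformations. We arrange it so that on each of the final boxes
the symbol satisfies a quantitative bracket condition, in the spirit
of Oleinik and Radkevich \cite{OR73}. The second is Kohn's proof
\cite{Ko73} of H\"ormander's theorem \cite{Ho67}, which turns this
condition into a lower bound for the operator. The third is a
counterpart of Kohn's argument in Hofer's geometry. It shows that the
same condition allows us to displace the sublevel set, after adding
one degree of freedom, with small energy. Qualitative results of this
kind for smooth submanifolds were obtained by Laudenbach and Sikorav
\cite{LS94} and G\"urel \cite{Gu08b}, and stable displacement was
used by Schlenk \cite{Sc06}. Relative Hofer norms like the one we use
appear in \cite{Ch00,Us14}, and the estimate of Poisson brackets
through commutators of flows appears in \cite{EPZ07}.

In Section \ref{SEC:prelim} we collect the results which we quote.
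Section \ref{SEC:decomp} contains the decomposition of the phase
space, and Section \ref{SEC:brackets} the bracket condition. In
Section \ref{SEC:operator} we estimate the operator, and in Section
\ref{SEC:displacement} the displacement energy. The main theorem and
its sharpness are established in Section \ref{SEC:main}. Section
\ref{SEC:subelliptic} is devoted to subelliptic operators on the
torus.

Throughout the paper $\Tn=(\R/2\pi\Z)^n$, and $C^\infty_b$ denotes the
space of smooth functions which are bounded with all derivatives. A
{\em cutoff} is a smooth function with values in $[0,1]$. Our symbols
and sets come in families, and membership of a symbol class always
means that the seminorms are bounded uniformly over the family. We
write $A\lesssim B$ or $A=O(B)$ if $|A|\leq CB$, where $C$ depends only
on $n$, on $\eps$, and on the bounds in the hypotheses, and
$A\approx B$ if $A\lesssim B\lesssim A$. For operators, $O(\cdot)$
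refers to the norm on $L^2$.

\section{Preliminaries}
\label{SEC:prelim}

In this section we recall the facts from the Weyl calculus and from
symplectic topology on which the paper relies.

We use the classes $S(m,g)$ of \cite[Chapter 18]{Ho85}. A metric $g$ on
$\R^{2n}$ is {\em admissible} if it is slowly varying and temperate,
and its Planck function $h_g$ is at most one. We write $f^w$ for the
Weyl quantization with Planck constant one, and $\#$ for the
composition of symbols. If $f_j\in S(m_j,g)$, then the term of order
$l$ in the expansion of $f_1\#f_2$, and the remainder which starts with
it, belong to $S(m_1m_2h_g^l,g)$. The first two terms are
$f_1f_2+\frac1{2i}\{f_1,f_2\}$. In particular,
\begin{equation}\label{EQ:sandwich}
 \chi\#f\#\chi-\chi^2f\in S(mh_g^2,g)
 \quad\text{if }\chi\in S(1,g),\ f\in S(m,g).
\end{equation}
Symbols in $S(1,g)$ give bounded operators on $L^2$. For constant
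metrics all this remains true for symbols whose values are operators
between Hilbert spaces. We will use the following two theorems.

\begin{theorem}[Fefferman--Phong {\cite{FP78}, \cite[Theorem 18.6.8]{Ho85}}]
\label{THM:FP}
If $g$ is admissible and $0\leq f\in S(h_g^{-2},g)$, then $f^w\geq-C$.
\end{theorem}

\begin{theorem}[Hofer {\cite{Ho93}, \cite[Chapter 5]{HZ94}}]
\label{THM:Hofer}
Let $H$ be a smooth compactly supported function on
$[0,1]\times\R^{2N}$, with time-one map $\va$. If
$\Omega\subset\R^{2N}$ is a symplectic image of a ball of radius $r$
and $\va(\Omega)\cap\Omega=\emptyset$, then $\pi r^2\leq2\sup|H|$.
\end{theorem}

We also need two elementary facts. If a function on a product of balls
with radii $\approx1$ is bounded, and its derivatives of all orders
$\geq N$ are bounded, then all its derivatives are bounded. We refer to
this as {\em interpolation}. If $F\geq0$ on $[-L,L]$, $|F''|\lesssim1$
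and $F(0)\lesssim L^2$, then
\begin{equation}\label{EQ:Glaeser}
 |F'(0)|^2\lesssim F(0).
\end{equation}

Let now $a\in C^\infty_b(\Tn\times\Rn)$ be real. The operator
$a^w(x,hD)$ acts both on $L^2(\Tn)$ and on $L^2(\Rn)$. On the torus it
differs by $O(h^2)$ from the real part of the operator with the
toroidal symbol $a(x,hk)$, $k\in\Zn$, so the choice between these
quantizations does not affect our results.

\begin{lemma}\label{LEM:torus}
The infima of the spectra of $a^w(x,hD)$ on $L^2(\Tn)$ and on
$L^2(\Rn)$ differ by $O(h^2)$.
\end{lemma}

\begin{proof}
Write $A=a^w(x,hD)$. Take a partition $\sum\chi_j(x)^2=1$ on $\Tn$ with
supports of diameter less than one, and its lift to $\Rn$. On both
spaces $A=\sum\chi_jA\chi_j+O(h^2)$. If $v\in C_0^\infty(\Rn)$ has
support of diameter less than one and $\mathcal Pv$ is its
periodization, then
$$
 (A\mathcal Pv,\mathcal Pv)_{L^2(\Tn)}
 =\sum_{k\in\Zn}(Av,v(\cdot+2\pi k))_{L^2(\Rn)}
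 =(Av,v)_{L^2(\Rn)}+O(h^2)\n v^2,
$$
because the kernel of $A$ is $O(h^N|x-y|^{-N})$ for $|x-y|\geq1$ and
every $N$. So a lower bound on either space gives the same bound, up
to $O(h^2)$, on the other.
\end{proof}

\section{Decomposition of the phase space}
\label{SEC:decomp}

In this section we cut the phase space into boxes on which, in
suitable symplectic coordinates, the symbol has a simple structure.
We fix $K\geq1$, an integer $d\geq\max(4,2K)$, and put $D=nd$. The
number $\Gamma$ is a large parameter, and no constant depends on it.

At {\em level} $k\in\{0,\dots,n\}$ we write points of $\R^{2n}$ as
$X=(x,\xi,Y)$, where $(x,\xi)\in\R^k\times\R^k$ are conjugate variables
and $Y\in\R^{2(n-k)}$. For $M\geq\Gamma$ we put
$$
 R_M=(\Gamma M)^{1/4},\qquad
 g_M=|dx|^2+\frac{|d\xi|^2}{M}+\frac{|dY|^2}{R_M^2},
$$
$$
 U_M(X_0,r)=\{|x-x_0|<r,\ |\xi-\xi_0|<rM^{1/2},\ |Y-Y_0|<rR_M\}.
$$
We call such a set a {\em box} of radius $r$, and $tU$ denotes the
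concentric box of radius $tr$. We note that $h_{g_M}\leq M^{-1/2}$, and
that $g_M\lesssim g_m$ if $m\lesssim M$.

Until the end of Section \ref{SEC:displacement} we are given a function
$b$ such that, at level zero,
\begin{equation}\label{EQ:standing}
 b\geq1,\qquad b\in S(M_0,g_{M_0})\text{ on }\R^{2n},\qquad M_0=\Gamma^K.
\end{equation}
We write $R_0=R_{M_0}$. In the next two definitions and in Lemma
\ref{LEM:size} the letter $b$ may also stand for the composition of
this function with a symplectomorphism.

\begin{defn}\label{DEF:cell}
A {\em cell} of level $k$ is a box $U=U_M(X_0,r)$ with $\xi_0=0$,
$r\approx1$ and $\Gamma\leq M\lesssim\Gamma^K$, on which
\begin{itemize}
\item[(C1)] $b\in S(M,g_M)$;
\item[(C2)] $\partial_{x_j}^db\in S(1,g_M)$ for $j=1,\dots,k$;
\item[(C3)] for $j=1,\dots,k$ we have
$$
 \xi_j=\sum_{|\alpha|<D}c_{j\alpha}\,\partial_x^\alpha\partial_{\xi_j}b
 +\sum_{i<j}c_{ji}\,\xi_i+c_j,
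$$
where $\partial_x^\alpha$ involves only $x_1,\dots,x_{j-1}$, and the
coefficients are real symbols in $S(1,g_M)$.
\end{itemize}
\end{defn}

Condition (C2) means that $b$ is a polynomial in $x$ of degree less
than $D$, up to a bounded error. On a cell we define
\begin{align*}
 m(\xi,Y)&=\Gamma+|\xi|^2+\sup_{|x-x_0|<r}
 \Big(b(x,0,Y)+\Gamma\n{\partial_Y^2b(x,0,Y)}^2\Big),\\
 \overline b(X)&=|\xi|^2+\sum_{|\alpha|<D}|\partial_x^\alpha b(X)|,
\end{align*}
where we take the operator norm of the Hessian. By (C1) we have
$\Gamma\leq m\lesssim M$.

\begin{lemma}\label{LEM:size}
There is $\rho\approx1$ with the following property. Let
$X_1\in\frac14U$, $m_1=m(\xi_1,Y_1)$, $R_1=R_{m_1}$, and
$$
 W=\{|x-x_0|<r,\ |\xi|<|\xi_1|+\rho m_1^{1/2},\ |Y-Y_1|<\rho R_1\}.
$$
Then $|\xi|<\frac r2M^{1/2}$ and $|Y-Y_0|<\frac r2R_M$ on $W$, we have
$b\in S(m_1,g_{m_1})$ on $W$, and
\begin{equation}\label{EQ:bbar}
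 |\xi|^2+\sup_{|x'-x_0|<r}b(x',0,Y)\lesssim\overline b(X),
 \qquad X\in W.
\end{equation}
The left hand side of \eqref{EQ:bbar} and the function $m$, divided by
$m_1$, are uniformly Lipschitz on $W$ for the metric $g_{m_1}$.
\end{lemma}

Here and below $\xi_1$, when it occurs together with $X_1$, is the
$\xi$-component of that point.

\begin{proof}
The first statement holds for small $\rho$ since $m_1\lesssim M$. For
fixed $x$ let
\begin{equation}\label{EQ:F}
 F(Z)=m_1^{-1}b(x,0,Y_1+R_1Z),\qquad|Z|<\rho.
\end{equation}
Then $F\geq0$, $F(0)\leq1$, $\n{F''(0)}\leq1$, and the fourth
derivatives of $F$ are bounded by (C1). Taylor's formula gives
$F(Z)+F(-Z)\lesssim1$, so $F\lesssim1$. In the same way, since
$\partial_\xi^2b$ is bounded and $b\geq0$,
\begin{equation}\label{EQ:xi}
 b(x,\xi,Y)\leq2b(x,0,Y)+C|\xi|^2,\qquad
 b(x,0,Y)\leq2b(x,\xi,Y)+C|\xi|^2
\end{equation}
on $W$. Hence $b\lesssim m_1$ on $W$.

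In the variables $(x,\xi/m_1^{1/2},Y/R_1)$ the derivative of order
$(\alpha,\beta,\gamma)$ of $b/m_1$ is
$O((M/m_1)^{1-|\beta|/2-|\gamma|/4})$ by (C1). It is therefore bounded
if $|\beta|+|\gamma|\geq4$. It is also bounded if $|\alpha|\geq D$, by
(C2). Interpolation gives $b\in S(m_1,g_{m_1})$ on $W$, and the
Lipschitz bounds follow. Finally, (C2) and Taylor's formula in $x$ give
$b(x',\xi,Y)\lesssim\overline b(X)$, since $b\geq1$. Together with
\eqref{EQ:xi} this proves \eqref{EQ:bbar}.
\end{proof}

The decomposition will stop on boxes of the following kind.

\begin{defn}\label{DEF:terminal}
A box $V=U_m(X_1,c)$ with $c\approx1$ is {\em terminal} if
$b\in S(m,g_m)$ and (C3) hold on $V$, with coefficients in $S(1,g_m)$,
and if
\begin{equation}\label{EQ:terminal}
 b\in S(\Lambda,g)\quad\text{and}\quad\Lambda\lesssim\overline b
 \quad\text{on }V,
\end{equation}
where the weight $\Lambda$ and the metric $g$ on $\R^{2n}$ are of one of
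two types.
\begin{itemize}
\item {\em Elliptic type:} $\Lambda\equiv m$ and $g=g_m$.
\item {\em Low type:} $m\approx\Gamma$, $\Lambda$ depends only on
$(\xi,Y)$, $1\leq\Lambda\lesssim\Gamma$,
$|\partial^\gamma\Lambda|\lesssim\Gamma^{1-|\gamma|/2}$ for
$|\gamma|\geq2$, and $g=|dx|^2+\Lambda^{-1}(|d\xi|^2+|dY|^2)$.
\end{itemize}
\end{defn}

For the low type \eqref{EQ:Glaeser} shows that $\Lambda^{1/2}$ is a
Lipschitz function of $(\xi,Y)$. Hence for both types $g$ is
admissible, $\Lambda$ is a weight for $g$, and
\begin{equation}\label{EQ:weight}
 \Lambda\in S(\Lambda,g),\qquad h_g\leq\Lambda^{-1/2},\qquad
 S(1,g_m)\subset S(1,g).
\end{equation}

\begin{prop}[Decomposition]\label{PROP:tree}
For large $\Gamma$ there is a rooted tree of depth at most $3n+2$ with
the following properties. Each vertex $v$ carries a function $b_v$,
which is $b$ composed with a symplectomorphism of $\R^{2n}$, a number
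$M_v$ with $\Gamma\leq M_v\lesssim\Gamma^K$, a constant metric $g_v$
with $h_{g_v}\leq M_v^{-1/2}$, and open sets $V_v^\circ\subset V_v$. We
have $b_v\in S(M_v,g_v)$ on $V_v$, and some cutoff in $S(1,g_v)$ is
supported in $V_v$ and equals one on $V_v^\circ$.

At the root $b_v=b$, $g_v=g_{M_0}$ and $V_v^\circ=V_v=\R^{2n}$, and for
its children the sets $V_{v'}$ are balls of radius $R_0/10$. At a leaf
$V_v$ is a terminal box for $b_v$, with $m=M_v$ and $g_m=g_v$, and
$V_v^\circ\subset\frac14V_v$. Every vertex which is not a leaf is of one
of the following two kinds.
\begin{itemize}
\item[(S)] {\em Subdivision.} For all children $v'$ we have
$b_{v'}=b_v$ and $g_v\lesssim g_{v'}\lesssim g^\flat$, where $g^\flat$ is
one constant metric with $h_{g^\flat}\leq\Gamma^{-1/2}$. The family
$\{V_{v'}\}$ is locally finite, and each of its members meets a bounded
number of the others. Some cutoff in $S(1,g_v)$ is supported in $V_v$
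and equals one on all $V_{v'}$. There are real
$\psi_{v'}\in S(1,g_{v'})$, supported in $V_{v'}^\circ$, with
$\sum\psi_{v'}^2=1$ on $V_v^\circ$.
\item[(C)] {\em Change of coordinates.} There is one child $v'$, with
$M_{v'}=M_v$ and $b_{v'}=b_v\circ\kappa$ for a symplectomorphism
$\kappa$. Composition with $\kappa$ is an isomorphism from $S(1,g_v)$
onto $S(1,g_{v'})$, and
$V_v^\circ\subset\kappa(V_{v'}^\circ)\subset\kappa(V_{v'})\subset V_v$.
There is a unitary operator $\Ucal$ such that
\begin{equation}\label{EQ:Egorov}
 \Ucal^*f^w\Ucal=(f\circ\kappa)^w+O(1),\qquad f\in S(M_v,g_v).
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
For a cell $U$ we always take $V_v=U$ and $V_v^\circ=\frac14U$. At level
zero (C2) and (C3) are void, so we subdivide the root into a lattice of
cells of radius $1/10$. It remains to show how a cell $U$ of level $k$
leads to terminal boxes and, if $k<n$, to cells of level $k+1$. We will
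use small constants $c_0,r_1,\tau,c_2,c_1$. They are chosen in this
order, and they depend on the level.

{\em 1. Subdivision of a cell.} Choose $c_0\leq\rho/4$ so that, in the
notation of Lemma \ref{LEM:size}, the box $U_{m_1}(X_1,c_0)$ lies in
$W\cap\frac12U$ and $\frac12\leq m/m_1\leq2$ on it. Thus the metric
$g_{m(\xi,Y)}$ is slowly varying. Take a maximal set of points
$X_\nu\in\frac14U$ for which the boxes $U_{m_\nu}(X_\nu,c_1/20)$ are
disjoint, where $m_\nu=m(\xi_\nu,Y_\nu)$. Then the boxes of radius
$c_1/2$ cover $\frac14U$, and each box of radius $c_0$ meets a bounded
number of the others. Hence there is a partition $\sum\psi_\nu^2=1$ on
$\frac14U$ with $\psi_\nu\in S(1,g_{m_\nu})$ supported in
$U_{m_\nu}(X_\nu,c_1)$. These boxes of radius $c_1$ are the sets
$V^\circ$ of the children. Their sets $V$ are the concentric boxes of
radius $c_2\leq c_0$ in cases (a) and (b) below, and of radius $c_0$ in
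case (c). This is a step of kind (S), with $g^\flat=g_\Gamma$.

We now fix one of the points and call it $X_1$. Conditions (C2) and (C3)
hold on $W$ with $g_{m_1}$ in place of $g_M$. There are three cases:
\begin{itemize}
\item[(a)] $\Gamma\geq\tau m_1$;
\item[(b)] (a) fails, and $|\xi_1|^2+\sup_xb(x,0,Y_1)\geq\tau m_1$;
\item[(c)] both (a) and (b) fail.
\end{itemize}

{\em 2. Terminal boxes.} In case (b), Lemma \ref{LEM:size} gives
$m_1\lesssim\overline b$ on $U_{m_1}(X_1,c_2)$ if $c_2$ is small compared
with $\tau$. So this box is terminal of elliptic type.

In case (a) we have $m_1\approx\Gamma$ and $R_1\approx\Gamma^{1/2}$. Let
$W'$ be defined like $W$, with $\rho/2$ in place of $\rho$. Take a cutoff
$\zeta(\xi,Y)\in S(1,g_{m_1})$ which equals one on $W'$ and is supported
in the projection of $W$, and put
$$
 \Lambda(\xi,Y)=1+\zeta(\xi,Y)
 \Big(|\xi|^2+\int_{|x-x_0|<r}b(x,0,Y)\,dx\Big).
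$$
This weight is of low type, and $\Lambda\lesssim\overline b$ on $W'$ by
\eqref{EQ:bbar}. All norms on polynomials of degree less than $D$ are
equivalent, so (C2) and the positivity of $b$ give
$\sup_xb(x,0,Y)\lesssim1+\int b(x,0,Y)\,dx$. By \eqref{EQ:xi} we get
$b\lesssim\Lambda$ on $W'$. Now let $X'\in U_{m_1}(X_1,c_2)$ and
$\Lambda'=\Lambda(X')$. For small $c$ the set
$$
 |x-x_0|<r,\qquad|(\xi,Y)-(\xi',Y')|<c\Lambda'^{1/2}
$$
lies in $W'$, and $b\lesssim\Lambda'$ on it. Consider $b/\Lambda'$ in the
variables $(x,\xi/\Lambda'^{1/2},Y/\Lambda'^{1/2})$. Its derivatives are
bounded if they have order at least two in $(\xi,Y)$, because
$\Lambda'\lesssim\Gamma$, or order at least $D$ in $x$, by (C2).
Interpolation gives $b\in S(\Lambda,g)$. So the box is terminal of low
type.

{\em 3. Change of coordinates.} In case (c), with $\tau<1/4$, we have
$k<n$, and there is a value $x=x_*$ for which the function $F$ in
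\eqref{EQ:F} satisfies $\n{F''(0)}^2>1/2$. Also $F(0)<\tau$, so
$|F'(0)|\lesssim\tau^{1/2}$ by \eqref{EQ:Glaeser}. After a linear map
which is both orthogonal and symplectic we can write $Z=(s,\sigma,Z')$,
where $s,\sigma$ are conjugate and $|\partial_\sigma^2F(0)|>1/2$. For
small $\tau$ the implicit function theorem gives
$$
 \partial_\sigma F=e(Z)\,(\sigma-\vartheta(s,Z'))\quad\text{for }
 |Z|<\rho_1,\qquad|e|\gtrsim1,\quad|\vartheta(0)|\lesssim\tau^{1/2}.
$$
Here $\rho_1\leq1$ and the bounds for $e$, $\vartheta$ and their
derivatives do not depend on $\tau$. We may assume that $\vartheta$ is
defined everywhere and has compact support. Let $\kappa_0$ be the
time-one map of the Hamiltonian
$$
 p_t(Z)=-s\,\omega_0(s)\,\vartheta(ts,Z'),
$$
where $\omega_0\in C_0^\infty(\R)$ equals one near $[-1,1]$. Along the
flow $s$ is constant, and for $|s|\leq1$ we have
$\dot\sigma=\frac d{dt}\big(t\vartheta(ts,Z'(t))\big)$. Thus
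$(\sigma-\vartheta)\circ\kappa_0=\sigma$ there. Moreover, $\kappa_0$
commutes with translations in $\sigma$, and
$|\kappa_0(0)|=|\vartheta(0)|$. Consequently, near the origin,
\begin{equation}\label{EQ:straight}
 \partial_\sigma(F\circ\kappa_0)=(e\circ\kappa_0)\,\sigma.
\end{equation}

We introduce the variables of level $k+1$ by
$$
 s=\Gamma^{-1/2}x_{k+1},\qquad\sigma=m_1^{-1/2}\xi_{k+1},\qquad
 Z'=Y'/R_1,
$$
and let $\kappa$ send $(x,x_{k+1},\xi,\xi_{k+1},Y')$ to
$(x,\xi,Y_1+R_1\kappa_0(Z))$. It is symplectic because
$R_1^2=(\Gamma m_1)^{1/2}$. For the child $v'$ we take
$$
 g_{v'}=|dx|^2+m_1^{-1}|d\xi|^2+|dZ|^2,
$$
and $V_{v'}$ is the set where $x$ is within $r_1$ of the $x$-component of
$X_1$, $|\xi|<r_1m_1^{1/2}$ and $|Z|<r_1$. The set $V_{v'}^\circ$ is
defined in the same way with $r_1/100$. We recall that
$|\xi_1|^2<\tau m_1$ and $|\kappa_0(0)|\lesssim\tau^{1/2}$. So if $r_1$ is
small, and then $\tau$ and $c_1$ are small, the inclusions in (C) hold
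and \eqref{EQ:straight} is valid on $V_{v'}$.

To prove \eqref{EQ:Egorov}, we note that the affine factors of $\kappa$
are quantized exactly. The remaining factor is the time-one map of
$P_t(Y)=R_1^2p_t(Y/R_1)$, and we take the unitary propagator of $P_t^w$.
If $f_t$ is the symbol $f$ transported by the flow of $P_t$, then $f_t$
is bounded in $S(m_1,g_{m_1})$. Since $P_t$ depends only on $Y$, the
symbol of $i[P_t^w,f_t^w]$ differs from $\{P_t,f_t\}$ by an element of
$S(m_1R_1^{-4},g_{m_1})=S(\Gamma^{-1},g_{m_1})$. Duhamel's formula gives
\eqref{EQ:Egorov}.

{\em 4. Cells of the next level.} Let $g_{m_1}$ now denote the metric of
level $k+1$. It differs from $g_{v'}$ only in that $\Gamma^{-1}dx_{k+1}^2$
is replaced by $dx_{k+1}^2$. We cover $V_{v'}^\circ$ by the eighths of a
row of boxes $U_{m_1}(\cdot,r_1/4)$, with centres on the axis of
$V_{v'}$ in the direction of $x_{k+1}$, at distance $r_1/100$ from each
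other. These boxes lie in the concentric half of $V_{v'}$, and this is a
step of kind (S). Let us check that they are cells for $b'=b\circ\kappa$.

Condition (C1) is clear. Conditions (C2) and (C3) for $j\leq k$ are
inherited, since $\kappa$ does not involve $(x,\xi)$. Next,
$\partial_{x_{k+1}}^db'\in S(m_1\Gamma^{-d/2},g_{m_1})$, which gives (C2)
for $j=k+1$ because $d\geq2K$. Finally, put $q=\partial_{\xi_{k+1}}b'$,
and display only its dependence on the old variables $(x,\xi)$. By
\eqref{EQ:straight}, (C2) and Taylor's formula,
$$
 (e\circ\kappa_0)\,\xi_{k+1}=q(x_*,0)
 =\sum_{|\alpha|<D}\frac{(x_*-x)^\alpha}{\alpha!}\,
 \partial_x^\alpha q(x,0)\quad\text{modulo }S(1,g_{m_1}).
$$
Moreover,
$$
 \partial_x^\alpha q(x,0)=\partial_x^\alpha q(x,\xi)
 -\sum_{i\leq k}\xi_i\int_0^1
 (\partial_{\xi_i}\partial_x^\alpha q)(x,t\xi)\,dt,
$$
and the integrals belong to $S(1,g_{m_1})$. All points used here
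correspond to points of $W$. Division by $e\circ\kappa_0$ gives (C3) for
$j=k+1$. Case (c) does not occur at level $n$, so the construction stops.
\end{proof}

\section{Poisson brackets on terminal boxes}
\label{SEC:brackets}

In this section we show that on a terminal box the weight $\Lambda$ is
controlled by Poisson brackets of functions which are bounded wherever
$b$ is bounded. On a terminal box $V$ of level $k$ we write
$\Scal^t=S(\Lambda^t,g)$. By \eqref{EQ:weight} we have
$\{\Scal^s,\Scal^t\}\subset\Scal^{s+t-1/2}$. We define the
{\em generators}
$$
 q_0=\Lambda^{-1/2}b,\qquad q_j=\partial_{\xi_j}b,\quad j=1,\dots,k.
$$
By \eqref{EQ:terminal} and \eqref{EQ:Glaeser},
\begin{equation}\label{EQ:subunit}
 q_j\in\Scal^{1/2}\quad\text{and}\quad q_j^2\lesssim b\quad
 \text{on }\tfrac34V,\qquad j=0,\dots,k.
\end{equation}
By an {\em iterated bracket} we mean a generator, or the Poisson bracket
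of a generator with an iterated bracket. All of these belong to
$\Scal^{1/2}$.

\begin{lemma}\label{LEM:brackets}
There are iterated brackets $p_1,\dots,p_l$, whose number and lengths are
bounded in terms of $n$ and $D$, such that
\begin{equation}\label{EQ:finite-type}
 \Lambda\lesssim1+p_1^2+\dots+p_l^2\quad\text{on }\tfrac34V.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Mcal$ be the module over the real symbols in $\Scal^0$ generated by
$1$ and the iterated brackets. It is closed under Poisson brackets.
Indeed, we have
\begin{equation}\label{EQ:Leibniz}
 \{fp,f'p'\}=ff'\{p,p'\}+f\{p,f'\}\,p'
 +\big(f'\{f,p'\}+p'\{f,f'\}\big)\,p.
\end{equation}
If $f,f'\in\Scal^0$ and $p,p'\in\Scal^{1/2}$, the coefficients on the
right are in $\Scal^0$. By Jacobi's identity, the bracket of two iterated
brackets is a linear combination of iterated brackets.

Suppose that $\xi_i\in\Mcal$ for all $i<j$. Then $\Mcal$ is stable under
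$\partial_{x_i}=\{\xi_i,\cdot\}$ for $i<j$, so (C3) gives
$\xi_j\in\Mcal$. By induction $\xi_1,\dots,\xi_k\in\Mcal$. Since
$\Lambda$ does not depend on $x$, it follows that
$\Lambda^{-1/2}\partial_x^\alpha b=\partial_x^\alpha q_0\in\Mcal$. Now
$$
 \Lambda\lesssim\overline b
 =|\xi|^2+\Lambda^{1/2}\sum_{|\alpha|<D}|\partial_x^\alpha q_0|
$$
implies $\Lambda\lesssim|\xi|^2+\sum_{|\alpha|<D}|\partial_x^\alpha q_0|^2$.
This proves \eqref{EQ:finite-type}, since the number of operations used
is bounded in terms of $n$ and $D$.
\end{proof}

Both the operator and the sublevel sets of $b$ will be estimated in terms
of one number,
\begin{equation}\label{EQ:T}
 T=\min\Big(\Gamma,\ \inf_{v}\ \inf_{\frac34V_v}\Lambda\Big)\geq1,
\end{equation}
where $v$ runs over the leaves of the tree and $\Lambda$ is the weight of
the leaf. If $T<\Gamma$, then only leaves of low type matter here.

\section{Estimates for the operator}
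\label{SEC:operator}

In this section we relate $T$ to the spectrum of $b^w$. We begin with
the estimate on a leaf, for which we follow Kohn's argument \cite{Ko73}.

\begin{lemma}\label{LEM:Kohn}
There are $\delta=\delta(n,K)\in(0,1]$ and $0<c\leq1$ such that for
every leaf $v$ and every real $\chi\in S(1,g_v)$ supported in
$V_v^\circ$ we have
$$
 \big(\chi^2(b_v-cT^\delta)\big)^w\geq-C.
$$
The constant $c$ does not depend on $\chi$.
\end{lemma}

\begin{proof}
We drop the index $v$. Take a cutoff $\zeta\in S(1,g_m)$ which is
supported in $\frac34V$ and equals one on $\frac12V$. We replace the
generators by $\zeta q_j$. This does not change the iterated brackets on
$\frac12V$, and makes them globally defined. By Theorem \ref{THM:FP} we
can choose $C$ so that
$$
 \n u_*^2=((\zeta^2b)^wu,u)+C\n u^2\geq\n u^2.
$$
Let us say that a real $q\in\Scal^{1/2}$ has {\em gain} $\eta\in(0,1]$ if
$\n{(fq)^wu}\lesssim\n u_*$ for all $f\in\Scal^{(\eta-1)/2}$. Here
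$(fq)^w$ may be replaced by $f^wq^w$ or $q^wf^w$, as these operators
differ by $O(1)$. If $q$ is a generator, then $q\#q-q^2\in\Scal^0$ and
$q^2\lesssim\zeta^2b$. So Theorem \ref{THM:FP} gives
$\n{q^wu}\lesssim\n u_*$, and $q$ has gain one.

Let $p$ have gain one, let $q$ have gain $\eta$, and put $P=p^w$,
$Q=q^w$. For real $f\in\Scal^{(\eta/2-1)/2}$ the operator
$G=(f^2\{p,q\})^w$ has its symbol in $\Scal^{(\eta-1)/2}$, and so does
$[P,G]$. By the calculus,
\begin{align*}
 \n{(f\{p,q\})^wu}^2&\leq|([P,Q]u,Gu)|+C\n u^2\\
 &\leq|(GQu,Pu)|+|([P,G]^*Qu,u)|+|(Pu,QGu)|+C\n u^2,
\end{align*}
and this is $O(\n u_*^2)$. Thus $\{p,q\}$ has gain $\eta/2$. It follows
that the brackets in Lemma \ref{LEM:brackets} have a common gain $\delta$.

Take a cutoff $\chi_1\in S(1,g_m)$ which is supported in $\frac12V$ and
equals one on $\frac14V$. By \eqref{EQ:finite-type} we can write
$\Lambda^{\delta/2}\chi_1=f_0+\sum f_ip_i$, where
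$$
 f_0=\frac{\Lambda^{\delta/2}\chi_1}{1+\sum p_j^2}\in\Scal^0,\qquad
 f_i=f_0p_i\in\Scal^{(\delta-1)/2}.
$$
Hence $\n{(\Lambda^{\delta/2}\chi_1)^wu}\lesssim\n u_*$, and therefore
$(\zeta^2b-c\Lambda^\delta\chi_1^2)^w\geq-C$ for some $0<c\leq1$. We
multiply this operator on both sides by $\chi^w$. By
\eqref{EQ:sandwich} we obtain $(\chi^2(b-c\Lambda^\delta))^w\geq-C$. It
remains to apply Theorem \ref{THM:FP} to
$\chi^2(\Lambda^\delta-T^\delta)\geq0$.
\end{proof}

\begin{prop}\label{PROP:operator}
Let $\lambda(b)$ be the infimum of the spectrum of $b^w$. For large
$\Gamma$ the following statements hold.
\begin{itemize}
\item[(i)] $\lambda(b)\geq cT^\delta-C$.
\item[(ii)] $\min(\lambda(b),\Gamma)\leq CT$.
\item[(iii)] If $T<\Gamma$, there is a symplectic embedding of the closed
unit ball whose image has diameter at most $R_0/5$ and lies in
$\{b\leq CT\}$.
\end{itemize}
\end{prop}

\begin{proof}
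For $0\leq\lambda\leq\Gamma$, a vertex $v$ and real $\chi\in S(1,g_v)$ we
consider the inequality
\begin{equation}\label{EQ:Q}
 \big(\chi^2(b_v-\lambda)\big)^w\geq-C.
\end{equation}
If $\chi$ is supported in $V_v$, the symbol here is in $S(M_v,g_v)$.

(i) Let $\lambda=cT^\delta$. We show, going from the leaves to the root,
that \eqref{EQ:Q} holds for all $\chi$ supported in $V_v^\circ$. For
leaves this is Lemma \ref{LEM:Kohn}. At a vertex of kind (C) it follows
from \eqref{EQ:Egorov}. At a vertex of kind (S) we write
$$
 \chi^2(b_v-\lambda)=\sum_{v'}f_{v'},\qquad
 f_{v'}=(\chi\psi_{v'})^2(b_v-\lambda),
$$
so that $f_{v'}^w\geq-C$ uniformly. Take cutoffs
$\zeta_{v'}\in S(1,g_{v'})$ which equal one on $V_{v'}^\circ$ and are
supported in $V_{v'}$. The column $\boldsymbol\zeta=(\zeta_{v'})$ is an
$\ell^2$-valued symbol in $S(1,g^\flat)$, and the diagonal matrix
$\mathbf f=\operatorname{diag}(f_{v'})$ is in $S(\Gamma^K,g^\flat)$. In the
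expansion of $\boldsymbol\zeta^*\#\mathbf f\#\boldsymbol\zeta$ the first
term is $\sum f_{v'}$ and all others vanish. The remainder after $N$ terms
gives an operator which is $O(\Gamma^{K-N/2})$. Therefore
$$
 \Big(\sum f_{v'}\Big)^w
 =(\boldsymbol\zeta^w)^*\,\mathbf f^w\,\boldsymbol\zeta^w+O(1)\geq-C.
$$
At the root we take $\chi=1$ and obtain (i).

(ii) We may assume that $T<\Gamma$ and $\lambda(b)\geq0$. Let
$\lambda=\min(\lambda(b),\Gamma)$. We show, now going from the root to the
leaves, that \eqref{EQ:Q} holds for all $\chi$ supported in $V_v$. At the
root it follows from \eqref{EQ:sandwich}, and steps of kind (C) are covered
by \eqref{EQ:Egorov}. For a step of kind (S), let $\chi_0\in S(1,g_v)$ be
the cutoff which equals one on $V_{v'}$, and let $\chi\in S(1,g_{v'})$ be
supported in $V_{v'}$. The terms in the expansion of
$\chi\#(\chi_0^2(b_v-\lambda))\#\chi$ involve $b_v-\lambda$ only on
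$V_{v'}$, where it belongs to $S(M_{v'},g_{v'})$. The first term is
$\chi^2(b_v-\lambda)$, the second vanishes, and the others are in
$S(1,g_{v'})$. The remainder is again $O(\Gamma^{K-N/2})$. This proves
\eqref{EQ:Q} for $v'$.

There are a leaf $v$ of low type and a point $X'\in\frac34V_v$ with
$\Lambda(X')\leq2T$. Since $\Lambda^{1/2}$ is Lipschitz,
\begin{equation}\label{EQ:low-point}
 b_v(X)\lesssim T(1+|X-X'|^2),\qquad X\in V_v.
\end{equation}
Take a cutoff $\chi\in S(1,g_v)$ which is supported in $V_v$ and equals one
on a box of fixed radius $r_2$ about $X'$. Fix $u_0\in C_0^\infty(\Rn)$ with
$\n{u_0}=1$, supported in the ball of radius $r_2/2$. Its Wigner function
$\mathcal W$ is rapidly decreasing, has integral one, and is supported in
$|x|\leq r_2/2$. Testing \eqref{EQ:Q} on the translate of $u_0$ to $X'$ in
the phase space, we get
$$
 \int\chi(X)^2(b_v(X)-\lambda)\,\mathcal W(X-X')\,dX\geq-C.
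$$
The box has size $\gtrsim\Gamma^{1/2}$ in $(\xi,Y)$, so
$\int\chi^2\mathcal W(\cdot-X')\geq1/2$ for large $\Gamma$. Now
\eqref{EQ:low-point} gives $\lambda\lesssim T$.

(iii) With $v$ and $X'$ as above, the symplectic map
$$
 (x,\xi,Y)\mapsto X'+(r_2x/2,\,2\xi/r_2,\,Y)
$$
sends the closed unit ball into $V_v$ for large $\Gamma$, and $b_v\lesssim T$
on its image. The maps $\kappa$ along the branch carry this image into the
set $V_{v'}$ of a child of the root.
\end{proof}

\section{Displacement of sublevel sets}
\label{SEC:displacement}

In this section we prove that the set $\{b\leq2\}$ is symplectically small
if $T$ is large. The argument is parallel to that of the previous section.
A compact set $S$ takes the place of a function $u$, and a relative Hofer
norm of the flow of $q$ takes the place of $\n{q^wu}$.

We add a pair of conjugate variables $(\theta,t_*)\in\R^2$ to $X\in\R^{2n}$.
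For an open set $V\subset\R^{2n}$ we consider smooth real Hamiltonians
$H(t,X,\theta)$ with compact support in $[0,1]\times V\times\R$. They do not
depend on $t_*$. Their flows $\va_H^t$ on $\R^{2n+2}$ are complete, preserve
$\theta$, and commute with translations in $t_*$. Their Poisson brackets
involve only the variable $X$. We recall that
\begin{equation}\label{EQ:difference}
 (\va_H^t)^{-1}\va_{H'}^t\quad\text{is generated by}\quad
 (H'-H)\circ\va_H^t.
\end{equation}
The time-one maps form a group $G_V$. For $\va\in G_V$ let $\n\va$ be the
infimum of $\sup|H|$ over all $H$ with $\va_H^1=\va$. This quantity is
subadditive, and it is invariant under inversion and conjugation.

We fix a compact set $S\subset\R^{2n}$ and define
$$
 N_V(\va)=\inf\{\n{\va'}:\ \va'\in G_V,\ \va'=\va\text{ on }S\times\R^2\}.
$$
For a function $f(X,\theta)$ we write $N_V(f)=N_V(\va_f^1)$. Enlarging $V$
can only decrease $N_V$, and the definition is invariant under symplectic
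changes of the variable $X$, applied also to $S$ and $V$.

\begin{lemma}\label{LEM:N}
Let $f,f',P,Q\in C_0^\infty(V\times\R)$ be real. Then $N_V(-f)=N_V(f)$ and
\begin{gather}
 N_V(f)\leq\sup_{S\times\R}|f|,\label{EQ:N1}\\
 N_V(f+f')\leq N_V(f)+N_V(f')+\sup|\{f,f'\}|,\label{EQ:N2}\\
 \begin{split}
 N_V(\{P,Q\})\leq{}&2N_V(P)+2N_V(Q)\\
 &+\sup|\{P,\{P,Q\}\}|+\sup|\{Q,\{P,Q\}\}|.
 \end{split}\label{EQ:N3}
\end{gather}
If $V_j\subset V$ are finitely many disjoint open sets and
$f_j\in C_0^\infty(V_j\times\R)$, then
\begin{equation}\label{EQ:N4}
 N_V\Big(\sum f_j\Big)\leq\max_jN_{V_j}(f_j).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\va_j'=\va_j$ on $S\times\R^2$ for $j=1,2$. On this set
$$
 \va_1\va_2=(\va_1\va_2'\va_1^{-1})\,\va_1',\qquad
 \va_1^{-1}=\va_1^{-1}(\va_1')^{-1}\va_1.
$$
So $N_V$ is subadditive on $G_V$ and invariant under inversion. Since
$N_V(\va)\leq\n\va$, it follows from \eqref{EQ:difference} that
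\begin{equation}\label{EQ:perturb}
 N_V(\va_{H'}^1)\leq N_V(\va_H^1)+\sup|H'-H|.
\end{equation}

Let $A=\sup_{S\times\R}|f|$. Take a smooth function $\beta$ on $\R$ which is
the identity near $[-A,A]$ and has $\sup|\beta|$ arbitrarily close to $A$.
The function $f$ is constant along its flow, so $f$ and $\beta\circ f$ have
the same trajectories starting in $S\times\R^2$. This proves \eqref{EQ:N1}.

By \eqref{EQ:difference} the path $\va_f^{-t}\va_{f+f'}^t$ is generated by
$f'\circ\va_f^t$, which differs from $f'$ by at most $\sup|\{f,f'\}|$. So
\eqref{EQ:N2} follows from \eqref{EQ:perturb}.

Put $Q'=Q\circ\va_P^1$. The path
$\va_Q^{-t}\va_{Q'}^t=\va_Q^{-t}\va_P^{-1}\va_Q^t\va_P^1$ is generated by
$(Q'-Q)\circ\va_Q^t$. By Taylor's formula along the flow of $P$, the function
$Q'-Q$ differs from $\{P,Q\}$ by at most $\sup|\{P,\{P,Q\}\}|$. Composition
with $\va_Q^t$ changes $\{P,Q\}$ by at most $\sup|\{Q,\{P,Q\}\}|$. So
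\eqref{EQ:N3} follows from \eqref{EQ:perturb} and subadditivity. For
\eqref{EQ:N4} we add Hamiltonians with disjoint supports.
\end{proof}

We fix a real $\omega\in C_0^\infty(\R)$ with $\omega(\theta)=\theta$ near
$[0,1]$. The next lemma is the only place where symplectic rigidity enters.

\begin{lemma}\label{LEM:rigid}
Let $S$ be a symplectic image of the closed unit ball, and let
$\chi\in C_0^\infty(\R^{2n})$ be real and equal to one near $S$. Then
$N_{\R^{2n}}(\omega(\theta)\chi(X))\geq\pi/8$.
\end{lemma}

\begin{proof}
On $S\times[0,1]\times\R$ the time-one map of $\omega\chi$ is a unit
translation in $t_*$. So any $\va_H^1$ which agrees with it on $S\times\R^2$
displaces $S\times(0,1)^2$. This set contains a symplectic ball of radius
$1/2$. We multiply $H$ by a compactly supported cutoff in $t_*$ which equals
one near the trajectories starting in $S\times[0,1]^2$. This does not increase
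$\sup|H|$, and Theorem \ref{THM:Hofer} gives $\pi/4\leq2\sup|H|$.
\end{proof}

In the rest of this section symbols are real, depend smoothly on $\theta$, and
have compact support in $(X,\theta)$. The symbol estimates refer to the
variable $X$ and are uniform in $\theta$.

\begin{prop}[Displacement]\label{PROP:displacement}
There is $\delta'=\delta'(n,K)>0$ with the following property. Let
$f\in S(1,g_{M_0})$, and let $V\subset\R^{2n}$ be an open set containing all
points within distance $R_0/5$ of the projection of $\supp f$. If $b\leq2$ on
$S\cap V$, then
$$
 N_V(f)\lesssim T^{-\delta'}.
$$
The constant does not depend on $S$, $V$, or the size of $\supp f$.
\end{prop}

\begin{proof}
We consider the children of the root for which $V_{v'}$ meets the projection of
$\supp f$, and all their descendants. For these vertices we transport $S$ by
the maps $\kappa$, so that $b_v\leq2$ on $S\cap V_v$. We will prove that
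\begin{equation}\label{EQ:H}
 N_{V_v}(f)\lesssim T^{-\delta'}\quad\text{for all }f\in S(1,g_v)
 \text{ supported in }V_v^\circ\times\R.
\end{equation}

{\em 1. Leaves.} We drop the index $v$ and write $N=N_V$. Recall that
$\Lambda\geq T$ on $\frac34V$. By \eqref{EQ:subunit} the generators are bounded
on $S\cap\frac34V$. Hence, if $p$ is a generator, \eqref{EQ:N1} gives
\begin{equation}\label{EQ:generator}
 N(fp)\lesssim T^{-s}\quad\text{for }s\geq0\text{ and }f\in\Scal^{-s}
 \text{ supported in }\tfrac34V\times\R.
\end{equation}
Let us now say that an iterated bracket $q$ has {\em gain} $\eta\in(0,\frac14]$
if $N(fq)\lesssim T^{-\eta}$ for all $f\in\Scal^{\eta-1/2}$ supported in
$V^\circ\times\R$. It then has every smaller gain as well. By
\eqref{EQ:generator} the generators have gain $\frac14$.

We claim that if $p$ is a generator and $q$ has gain $\eta$, then $\{p,q\}$ has
gain $\eta/3$. Let $f\in\Scal^{\eta/3-1/2}$ be supported in $V^\circ\times\R$.
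Take a cutoff $\zeta\in\Scal^0$ which is supported in $\frac34V\times\R$ and
equals one near $\supp f$, and put
$$
 P=\zeta\Lambda^{-2\eta/3}p\in\Scal^{1/2-2\eta/3},\qquad
 Q=f\Lambda^{2\eta/3}q\in\Scal^{\eta}.
$$
Then $N(P)\lesssim T^{-2\eta/3}$ by \eqref{EQ:generator}, and
$N(Q)\lesssim T^{-\eta}$ by assumption. Further,
$$
 \{P,Q\}\in\Scal^{\eta/3},\quad\{P,\{P,Q\}\}\in\Scal^{-\eta/3},\quad
 \{Q,\{P,Q\}\}\in\Scal^{4\eta/3-1/2}\subset\Scal^{-\eta/3}.
$$
So \eqref{EQ:N3} gives $N(\{P,Q\})\lesssim T^{-\eta/3}$. By
\eqref{EQ:Leibniz},
$$
 f\{p,q\}=\{P,Q\}+f_1p+f_2q,
$$
where $f_1,f_2\in\Scal^{\eta/3-1/2}$ are supported in $\supp f$. For each of
the three terms on the right $N$ is $O(T^{-\eta/3})$, and their mutual brackets
are in $\Scal^{2\eta/3-1/2}\subset\Scal^{-\eta/3}$. The claim follows from
\eqref{EQ:N2}.

Thus the brackets in Lemma \ref{LEM:brackets} have a common gain
$\delta'\leq\frac14$. Given $f\in S(1,g_v)\subset\Scal^0$ supported in
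$V^\circ\times\R$, we write
$$
 f=f_0+\sum_i(f_0p_i)\,p_i,\qquad f_0=\frac f{1+\sum p_j^2}\in\Scal^{-1}.
$$
Here $f_0p_i\in\Scal^{-1/2}$. All summands are in $\Scal^0$, so their mutual
brackets are $O(T^{-1/2})$. Now \eqref{EQ:N1} and \eqref{EQ:N2} give
\eqref{EQ:H}.

{\em 2. Other vertices.} At a vertex of kind (C), estimate \eqref{EQ:H} follows
from the same estimate for the child, by symplectic invariance. At a vertex of
kind (S) we write $f=\sum\psi_{v'}^2f$, which is a finite sum. The children can
be divided into a bounded number of classes so that the sets $V_{v'}$ in each
class are disjoint. Let $f^{(j)}$ be the sum over the $j$th class. By
\eqref{EQ:N4} we have $N_{V_v}(f^{(j)})\lesssim T^{-\delta'}$. Since
$f^{(j)}\in S(1,g^\flat)$, the brackets $\{f^{(i)},f^{(j)}\}$ are
$O(\Gamma^{-1/2})$, and $\Gamma\geq T$. So \eqref{EQ:N2} gives \eqref{EQ:H}.
At the root the same argument applies with $V$ in place of $V_v$, and this
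completes the proof.
\end{proof}

\section{The bottom of the spectrum}
\label{SEC:main}

In this section we combine the previous results. The phase space is
$\Tn\times\Rn$ or $\Rn\times\Rn$, the operator $a^w(x,hD)$ acts on $L^2(\Tn)$ or
$L^2(\Rn)$ respectively, $\lambda_h(a)$ is the infimum of its spectrum, and
$\mu_h(a)$ is defined by \eqref{EQ:mu}.

\begin{theorem}[Spectrum and Gromov width]\label{THM:main}
Let $0<\eps\leq1$, and let $a\geq0$ belong to a bounded subset of $C^\infty_b$.
Then for all $0<h\leq1$ we have
$$
 C^{-1}\mu_h(a)-Ch^{2-\eps}\ \leq\ \lambda_h(a)\ \leq\
 C\mu_h(a)+Ch^{2-\eps},
$$
where $C$ depends only on $n$, $\eps$ and the bounded subset.
\end{theorem}

\begin{proof}
Both $\lambda_h(a)$ and $\mu_h(a)$ are bounded, so we may assume that $h$ is
small. We first work on $\Rn$. For $E\geq h^{2-\eps}$ put
\begin{equation}\label{EQ:scaling}
 b(Y)=1+E^{-1}a(h^{1/2}Y),\qquad\Gamma=h^{-\eps},\qquad K=\frac{2-\eps}\eps.
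\end{equation}
Then $M_0=h^{\eps-2}$, $R_0=h^{-1/2}$, and \eqref{EQ:standing} holds uniformly
in $a$, $h$ and $E$. We have $\lambda(b)=1+\lambda_h(a)/E$, and symplectic unit
balls in the variable $Y$ correspond to symplectic balls of radius $\sqrt h$ for
$a$. Let $T$ be given by \eqref{EQ:T}, and let $T_0$ be a large constant. There
are two possibilities.

If $T\geq T_0$, then $\lambda(b)\geq2$ by Proposition \ref{PROP:operator}(i).
Moreover, $\{b\leq2\}$ contains no symplectic image $S$ of the closed unit ball.
Otherwise we could take a cutoff $\chi\in C_0^\infty$ which equals one near $S$
and has uniformly bounded seminorms in $S(1,g_{M_0})$. Lemma \ref{LEM:rigid} and
Proposition \ref{PROP:displacement} would give $\pi/8\leq CT_0^{-\delta'}$, which
is false for large $T_0$. Thus
\begin{equation}\label{EQ:high}
 \lambda_h(a)\geq E\quad\text{and}\quad\mu_h(a)\geq E.
\end{equation}
If $T<T_0$, and $h$ is so small that $\Gamma$ is much larger than $T_0$, then
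parts (ii) and (iii) of Proposition \ref{PROP:operator} give
\begin{equation}\label{EQ:low}
 \lambda_h(a)\leq CE\quad\text{and}\quad\mu_h(a)\leq CE.
\end{equation}
For $E=\max(2\mu_h(a),h^{2-\eps})$ the alternative \eqref{EQ:high} is impossible,
and \eqref{EQ:low} gives the right inequality of the theorem. For
$E=\max(2\lambda_h(a),h^{2-\eps})$ it is again impossible. Then \eqref{EQ:low} and
the bound $\lambda_h(a)\geq-Ch^2$ give the left inequality.

On the torus we regard $a$ as a periodic function. By Lemma \ref{LEM:torus} this
changes $\lambda_h(a)$ by $O(h^2)$. Every embedding of a ball into $\Tn\times\Rn$
lifts to $\R^{2n}$, so the second inequality in \eqref{EQ:high} holds on the torus
too. The ball which gives the second inequality in \eqref{EQ:low} has diameter at
most $1/5$ in the original variables, so it projects injectively to
$\Tn\times\Rn$. The theorem follows as before.
\end{proof}

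\begin{corollary}[Symplectic monotonicity]\label{COR:monotone}
Let $a_1,a_2\geq0$ belong to a bounded subset of $C^\infty_b$. Let $\Psi$ be a
symplectic embedding of the phase space into itself, or a locally uniform limit of
such embeddings. If $a_2\circ\Psi\leq a_1$, then
$$
 \lambda_h(a_2)\leq C\lambda_h(a_1)+C'h^{2-\eps},
$$
where $C$ and $C'$ do not depend on $\Psi$.
\end{corollary}

\begin{proof}
Since the ball in \eqref{EQ:mu} is compact and $a_2$ is uniformly continuous, we
have $\mu_h(a_2)\leq\mu_h(a_1)$. It remains to apply Theorem \ref{THM:main} to both
symbols.
\end{proof}

We now show that $\eps$ cannot be taken to be zero. The reason is that small
obstacles are invisible to the Laplacian but not to symplectic balls. The
displacement used here is of the kind considered by Viterbo \cite{Vi00}.

\begin{prop}[Sharpness]\label{PROP:sharp}
Let $n\geq2$. There are $c>0$ and a bounded sequence $a_j\geq0$ in
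$C^\infty_b(\Tn\times\Rn)$ such that $\lambda_h(a_j)\leq h^2$ and
$\mu_h(a_j)\geq cj^2h^2$ for all sufficiently small $h$, depending on $j$.
\end{prop}

\begin{proof}
Let $L_j=(\pi/j)\Zn$. Points have zero Newtonian or logarithmic capacity for
$n\geq2$. So for small $r_j>0$ there is a non-zero $u_j\in C^\infty(\Tn)$ which
vanishes on the balls of radius $r_j$ about $L_j$ and satisfies
$\n{\nabla u_j}\leq\n{u_j}$. Let $W_j\geq0$ be smooth on $\Tn$, positive exactly on
these open balls, and such that $\n{W_j}_{C^j}\leq1$. Put
$$
 a_j(x,\xi)=\frac{|\xi|^2}{1+|\xi|^2}+W_j(x).
$$
Testing on $u_j$ gives $\lambda_h(a_j)\leq h^2$.

Let $E=cj^2h^2$. For small $h$ we have $|\xi|\leq2\sqrt E$ and
$\operatorname{dist}(x,L_j)\geq r_j/2$ on $\{a_j\leq E\}$. Take a smooth periodic
function $w$ on $\R$ with $|w|\leq\pi/j$, such that $|w'|=1$ at all points whose
distance from $(\pi/j)\Z$ is at least $r_j/(2\sqrt n)$. The time-one map of
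$H=5\sqrt E\sum_iw(x_i)$ changes $\xi$ by at least $5\sqrt E$ on $\{a_j\leq E\}$,
so it displaces the lift of this set to $\R^{2n}$. We have
$\sup|H|\leq5n\pi\sqrt c\,h$. For small $c$, Theorem \ref{THM:Hofer}, applied to a
cutoff of $H$, shows that the set contains no symplectic ball of radius $\sqrt h$.
\end{proof}

\section{Applications to subelliptic operators on the torus}
\label{SEC:subelliptic}

In this section we apply our results to toroidal symbols. Let
$\sigma\in S^2_{1,0}(\Tn\times\Zn)$ be non-negative, and let
$$
 \sigma(X,D)u(x)=\sum_{k\in\Zn}e^{ix\cdot k}\,\sigma(x,k)\,\widehat u(k).
$$
By \cite[Theorem 5.2]{RT10}, $\sigma$ is the restriction of a symbol
$\widetilde\sigma\in S^2_{1,0}(\Tn\times\Rn)$, which is unique modulo $S^{-\infty}$
and may be taken real. The real part of $\sigma(X,D)$ equals
$\widetilde\sigma^w+O(1)$. On each unit cube in $\xi$ the function
$\widetilde\sigma$ differs by $O(1)$ from the multilinear interpolant of its values
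at the vertices, because $\partial_\xi^2\widetilde\sigma$ is bounded. So
$\widetilde\sigma$ is bounded from below.

\begin{theorem}[Subellipticity and non-squeezing]\label{THM:subelliptic}
Let $0<s\leq1$. The following conditions are equivalent.
\begin{itemize}
\item[(i)] There are $c,C>0$ such that for all $u\in C^\infty(\Tn)$
$$
 \operatorname{Re}\,(\sigma(X,D)u,u)\geq c\n u_{H^s}^2-C\n u_{L^2}^2.
$$
\item[(ii)] There are $c,\rho>0$ such that the closed unit ball has no symplectic
embedding into
$$
 \Omega_{c,\rho}=\{(x,\xi)\in\Tn\times\Rn:\ |\xi|>\rho,\
 \widetilde\sigma(x,\xi)<c|\xi|^{2s}\}.
$$
\end{itemize}
\end{theorem}

\begin{proof}
Neither condition is affected by adding a constant, so we assume that
$\widetilde\sigma\geq0$. Take a cutoff $\phi\in C_0^\infty(\Rn\setminus0)$ which
equals one for $\frac14\leq|\xi|\leq4$, and put
$$
 a_h(x,\xi)=\phi(\xi)^2h^2\widetilde\sigma(x,\xi/h)+1-\phi(\xi)^2.
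$$
These symbols are non-negative and bounded in $C^\infty_b$, and by
\eqref{EQ:sandwich}
\begin{equation}\label{EQ:dyadic}
 a_h^w(x,hD)=h^2\phi(hD)\,\widetilde\sigma^w\,\phi(hD)+1-\phi(hD)^2+O(h^2).
\end{equation}
The map $(x,\xi)\mapsto(x,h\xi)$ turns symplectic unit balls into symplectic balls
of radius $\sqrt h$. We will take $\eps=s$, so that $h^{2-\eps}$ is much smaller
than $h^{2-2s}$. Let $\phi_0$ be a cutoff supported in $\frac12\leq|\xi|\leq2$ such
that $\sum_{j\in\Z}\phi_j^2=1$ for $\xi\neq0$, where $\phi_j(\xi)=\phi_0(2^{-j}\xi)$.

Assume (ii). If $c'$ and $h$ are small, then $\phi^2\geq\frac12$ on
$\{a_h<c'h^{2-2s}\}$, and this set corresponds to a subset of $\Omega_{c,\rho}$.
Hence $\mu_h(a_h)\geq c'h^{2-2s}$, and Theorem \ref{THM:main} gives
$\lambda_h(a_h)\gtrsim h^{2-2s}$ for small $h$. We apply this and \eqref{EQ:dyadic},
with $h=2^{-j}$, to $u_j=\phi_j(D)u$. For all $j\geq0$ we get
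$$
 (\widetilde\sigma^wu_j,u_j)\geq(c''2^{2js}-C)\n{u_j}^2.
$$
Since $\widetilde\sigma^w=\sum_{j\geq0}\phi_j(D)\widetilde\sigma^w\phi_j(D)+O(1)$,
summation gives (i).

Assume (i). By \eqref{EQ:dyadic} and Lemma \ref{LEM:torus} there is $c_*>0$ such that
$\lambda_h(a_h)\geq c_*h^{2-2s}$ for small $h$, both on $\Tn$ and on $\Rn$. Suppose
that $\Omega_{c,\rho}$ contains a symplectic unit ball, and let $S\subset\R^{2n}$ be
its lift. Take a cutoff $\chi_0\in C_0^\infty(\Rn)$, with uniformly bounded
derivatives, which equals one near the projection of $S$ to the $x$-space. Put
$$
 f_j=\omega(\theta)\chi_0(x)\phi_j(\xi)^2,\qquad
 V_j=\{2^{j-2}<|\xi|<2^{j+2}\},\qquad f=\sum_{j\in J}f_j,
$$
where $J$ is a finite set of integers with $2^j\geq\rho/4$, chosen so that
$\sum_{j\in J}\phi_j^2=1$ near $S$. By Lemma \ref{LEM:rigid} we have
$N_{\R^{2n}}(f)\geq\pi/8$.

Fix $j\in J$, and let $h=2^{-j}$ and $E=16c\,h^{2-2s}$. If $\rho$ is large in terms
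of $c$, then $E\geq h^{2-\eps}$. We define $b$ by \eqref{EQ:scaling} with $a=a_h$, in
the symplectic coordinates $Y=(h^{-1/2}x,h^{1/2}\xi)$. Then $b\leq2$ on $S\cap V_j$
and $\lambda(b)\geq c_*/(16c)$. Proposition \ref{PROP:operator}(ii) gives
$T\gtrsim\min(c^{-1},\rho^s)$, and so Proposition \ref{PROP:displacement} yields
$$
 N_{V_j}(f_j)\lesssim(c+\rho^{-s})^{\delta'}.
$$
The sets $V_j$ with $j$ in one residue class modulo $4$ are disjoint, and
$\{f_i,f_j\}=O(\rho^{-1})$. By \eqref{EQ:N4} and \eqref{EQ:N2},
$$
 \pi/8\leq N_{\R^{2n}}(f)\lesssim(c+\rho^{-s})^{\delta'}+\rho^{-1}.
$$
This is impossible if we choose first $c$ small and then $\rho$ large. Hence (ii)
holds.
\end{proof}

\begin{rem}
Theorem \ref{THM:subelliptic} applies in particular to the operators
$-\sum\partial_i\,a_{ij}(x)\,\partial_j$ on $\Tn$, where $(a_{ij})$ is any smooth real
symmetric non-negative matrix. Their Weyl symbols equal $\sum a_{ij}\xi_i\xi_j$ up to
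a bounded term. So the orders $s$ for which such an operator is subelliptic are
determined by the Gromov widths of the sets
$\{|\xi|>\rho,\ \sum a_{ij}\xi_i\xi_j<c|\xi|^{2s}\}$.
\end{rem}

\end{document}
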